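\documentclass[oneside,12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\NN{{\mathbb N}}
\def\P{{\mathsf P}}
\def\E{{\mathsf E}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cP{\mathcal{P}}
\def\one{{\bf 1}}
\def\eps{\epsilon}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\title[Strongly VRRW on a graph of bounded degree]{Strongly Vertex-Reinforced Random Walk on a graph of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Vertex-Reinforced Random Walk (VRRW) on an arbitrary graph of bounded degree, for a class of weights containing $w(n)=(n+1)^\alpha$ for every $\alpha>1$. We prove that the walk localizes a.s.\ on a clique, and that a given clique with $k$ sites is selected with positive probability if and only if $\sum_n w(n)^{(k-2)/(k-1)}/n^2<\infty$. This extends a theorem of Bena\"im, Raimond and Schapira on complete graphs, and decides its critical cases. We also prove, for all nondecreasing weights, the bound on the number of attracting sites conjectured by Cotar and Thacker.
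\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected graph of bounded degree, finite or infinite, with at least two sites and no loops, and let $w:\NN\to(0,\infty)$. The VRRW on $G$ with weight $w$ starts from a given site $X_0$ and moves according to
$$\P(X_{n+1}=y\mid\cF_n)=\frac{w(Z_n(y))}{\sum_{u\sim X_n}w(Z_n(u))}\,\one_{\{y\sim X_n\}}.$$
Here $Z_n(y)$ counts the visits to $y$ up to time $n$, and $(\cF_n)$ is the natural filtration. Our subject is the set $S$ of sites visited infinitely often, in the strongly reinforced regime
\begin{equation}\label{strong}
\sum_{n\ge0}1/w(n)<\infty .
\end{equation}

The model is due to Pemantle \cite{P2}. Bena\"im, Raimond and Schapira \cite{BRS} studied it on a complete graph with $w(n)=(n+1)^\alpha$, $\alpha>1$ (see also \cite{RT}, which corrects one step of their proof). They showed that the occupation measure converges to the uniform measure on $S$, and that the value $\#S=k\ge3$ is possible if $\alpha<(k-1)/(k-2)$ and impossible if $\alpha>(k-1)/(k-2)$.

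\medskip
We treat every graph $G$, and every weight such that the local exponents $\alpha_n:=n\big(w(n+1)/w(n)-1\big)$ satisfy
\begin{equation}\label{hyp}
1<\liminf_{n\to\infty}\alpha_n\le\limsup_{n\to\infty}\alpha_n<\infty .
\end{equation}
A \emph{clique} is a set of at least two pairwise adjacent sites, not necessarily maximal.

\begin{theorem}\label{main}
Assume \eqref{hyp}.
\begin{itemize}
\item[(i)] Almost surely $S$ is a clique, and $\liminf Z_n(x)/n>0$ for all $x\in S$. If $(\alpha_n)$ converges, then a.s.\ $Z_n/n$ converges to the uniform measure on $S$.
\item[(ii)] For every clique $I$ with $k$ sites,
\begin{equation}\label{test}
\P(S=I)>0\quad\Longleftrightarrow\quad\sum_{n\ge1}\frac{w(n)^{(k-2)/(k-1)}}{n^2}<\infty .
\end{equation}
\end{itemize}
\end{theorem}

For $w(n)=(n+1)^\alpha$, the possible values of $S$ are thus exactly the cliques with at most $\lceil\alpha/(\alpha-1)\rceil$ sites. In particular, localization on $k$ sites does not occur at the critical value $\alpha=(k-1)/(k-2)$, which was left open in \cite{BRS}. The actual transition lies on a logarithmic scale. For example, with $w(n)=(n+1)^2/\log^\beta(n+2)$, a triangle can trap the walk if and only if $\beta>2$.

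The closest results on general graphs are those of Cotar and Thacker \cite{CT}. They proved that $\#S=2$ a.s.\ in each of the following cases: if $\sum n/w(n)<\infty$; if $G$ is triangle-free and $\sum\sqrt n/w(n)<\infty$; if $G$ is bipartite and $w$ is, for instance, nondecreasing and satisfies \eqref{strong}. For power weights the first two conditions read $\alpha>2$ and $\alpha>3/2$. Theorem \ref{main} gives $\#S=2$ on all triangle-free graphs for all $\alpha>1$. They also conjectured \cite[Section 1.3.2]{CT} that $\sum n^{1/k}/w(n)<\infty$ implies $\#S\le k+1$. Our second result proves this for nondecreasing weights, under a weaker condition and without \eqref{hyp}. Set $W(n):=\sum_{\ell\ge n}1/w(\ell)$.

\begin{theorem}\label{mono}
Let $w$ be eventually nondecreasing and satisfy \eqref{strong}, and let $k\ge1$. If $\liminf_n nW(n)^k=0$, then $\#S\le k+1$ almost surely. This applies in particular when $\sum_n n^{1/k}/w(n)<\infty$.
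\end{theorem}

The conjecture in \cite{CT} also allows non-monotone weights and real initial counts, which we do not treat. We do not know whether $S$ is a clique for all nondecreasing weights satisfying \eqref{strong}, such as those of order $n\log^2n$. For linear weights, trapping with positive probability near complete multipartite subgraphs is proved in \cite{V,BT}.

Several of our tools come from earlier work. The time change in Section \ref{secmono} is a discrete form of Rubin's construction \cite{D}; compare \cite{T,QT}. Lemma \ref{flux} is the path-independent bound of \cite{CL,CT}, and Lemma \ref{average} is the averaging method of \cite{B,BRS}. To exclude a given behaviour we exploit fluctuations of order $\sqrt n$, as in Pemantle's non-convergence theorem \cite{P1}. We produce them by perturbing the transition probabilities, in the spirit of \cite{T}, and compare trajectories through quadratic forms, as in the cone method of hyperbolic dynamics.

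Section \ref{secframe} reduces the problem to finite graphs. Section \ref{secmono} shows that no site of $S$ lags far behind the most visited one, and proves Theorem \ref{mono}. Section \ref{secpseudo} turns any event of positive probability into a large family of approximate solutions of a differential equation. Section \ref{secclique} shows that such a family can exist only on a complete graph. That case is studied in Section \ref{seccomplete}, where the proof of Theorem \ref{main} is completed.

\section{A general framework}\label{secframe}

By \cite[Theorem 5.1]{BRS}, under \eqref{strong} the VRRW on a graph of bounded degree visits a.s.\ finitely many sites. So $S$ is finite and connected, it has at least two sites, and the walk eventually stays in it.

Let $E\subset G$ be a connected set of $N$ sites, $2\le N<\infty$, with the induced graph structure. Denote by $A$ its adjacency matrix and by $(e_x)$ the canonical basis of $\RR^E$. For $(z,x)\in\NN^E\times E$, let $\P_{z,x}$ be the law of the VRRW on $E$ started at time $n_0=\sum_yz_y$ from $Z_{n_0}=z$, $X_{n_0}=x$. With this convention $Z_{n+1}=Z_n+e_{X_{n+1}}$ and $\sum_yZ_n(y)=n$. Let $\cA$ be the event that all sites of $E$ are visited infinitely often.

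\begin{lemma}\label{restrict}
Condition the walk on $G$ on a finite history which ends at $x\in E$ and has counts $z$ on $E$. The law of its future, restricted to the paths staying in $E$, has density
\begin{equation}\label{density}
\prod_{j\ge n_0}\frac{\sum_{y\sim X_j,\,y\in E}w(Z_j(y))}{\sum_{y\sim X_j,\,y\in G}w(Z_j(y))}
\end{equation}
with respect to $\P_{z,x}$, the counts outside $E$ being frozen.
\end{lemma}

\begin{proof}
For a finite path in $E$, the ratio of its two probabilities is the corresponding partial product. These products decrease, and we let the length tend to infinity.
\end{proof}

There are countably many $E$ and countably many finite histories. Hence, to prove an almost sure asymptotic statement on $\{S=E\}$, it is enough to prove it $\P_{z,x}$-a.s.\ on $\cA$, for all $x$ and all $z$ with large coordinates. In doing so we may modify finitely many values of $w$. From now on we work on $E$ and write $\P=\P_{z,x}$, unless stated otherwise.

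\section{The case of nondecreasing weights}\label{secmono}

In this section $w$ is nondecreasing and satisfies \eqref{strong}.

\subsection{Excursions away from the most visited sites}
We assign to the $n$-th step the duration
$$h_n:=\Big(\sum_{y\sim X_n}w(Z_n(y))\Big)^{-1},$$
so that a jump to $y\sim X_n$ has probability $h_nw(Z_n(y))$. For any finite stopping time $\sigma$, any $y\in E$ and any $\ell\ge0$, it follows that
\begin{equation}\label{clock}
\E\Big[\sum_{n\ge\sigma}h_n\one_{\{X_n\sim y,\,Z_n(y)\ge\ell\}}\,\Big|\,\cF_\sigma\Big]
=\E\Big[\sum_{n\ge\sigma}\frac{\one_{\{X_{n+1}=y,\,Z_n(y)\ge\ell\}}}{w(Z_n(y))}\,\Big|\,\cF_\sigma\Big]\le W(\ell).
\end{equation}
Set $M_n=\max_yZ_n(y)$, and call a time $n$ \emph{leading} if $Z_n(X_n)=M_n$. The sequence $(M_n)$ can increase only at leading times. Define $b_0=0$ and $b_j=1+Nb_{j-1}$.

\begin{lemma}\label{excursion}
Let $\Gamma\subset E$ with $\#(E\setminus\Gamma)=j$, and let $x\in\Gamma$ and $y\notin\Gamma$ be adjacent. Under $\P_{z,y}$, let $\tau$ be the first time which is leading or at which the walk is in $\Gamma$. Then
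$$\E\Big[\sum_{n_0\le n<\tau}h_n\Big]\le b_j\,\frac{w(\max z)}{w(z_x)w(z_y)} .$$
\end{lemma}

\begin{proof}
We use induction on $j$. For $n<\tau$ we have $M_n=\max z$ and $Z_n(x)=z_x$. Let $T=\sum_{n<\tau}h_n\one_{\{X_n=y\}}$. At most one of the steps made from a time $n<\tau$ goes from $y$ to $x$, so $w(z_x)\E[T]\le1$.

The times before $\tau$ spent away from $y$ split into excursions; there are none if $j=1$. Each excursion begins with a jump from $y$ to some $y'\notin\Gamma$, made at a time $n$ with $n+1<\tau$. It stops at the next time which is leading or at which the walk is in $\Gamma\cup\{y\}$. By the induction hypothesis and the monotonicity of $w$, its conditional mean duration is at most
$$b_{j-1}\frac{w(\max z)}{w(z_y)\,w(Z_n(y'))}.$$
The jump to $y'$ has probability $h_nw(Z_n(y'))$. Summing over $y'$ and $n$ gives
$$\E\Big[\sum_{n<\tau}h_n\Big]\le\Big(1+Nb_{j-1}\frac{w(\max z)}{w(z_y)}\Big)\E[T].$$
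Since $w(\max z)\ge w(z_y)$, the lemma follows.
\end{proof}

For $M>\max z$, let $\sigma_M$ be the first time at which $M_n=M$. Set
$$r_M:=2Nb_NW(\lceil M/N\rceil),\qquad \cG_M:=\{W(Z_{\sigma_M}(y))\le r_M\ \text{for all }y\in E\}.$$

\begin{proposition}\label{nolag}
Almost surely on $\cA$, the event $\cG_M$ holds for all large $M$.
\end{proposition}

\begin{proof}
Let $n$ be a leading time, with $X_n=x$. Suppose that the walk jumps to $y$ and that $n+1$ is not leading. A return to $x$ cannot precede the next leading time. So Lemma \ref{excursion}, with $\Gamma=\{x\}$, bounds the mean duration from $n+1$ to the next leading time by $b_{N-1}/w(Z_n(y))$. Averaging over $y$, the mean duration from $n$ to the next leading time is at most $(1+Nb_{N-1})h_n=b_Nh_n$.

Each visit to a site after time $n_0$ is preceded by a visit to one of its at most $N-1$ neighbours. Therefore, if $M$ is large, at every leading time $n\ge\sigma_M$ the site $X_n$ has a neighbour $y$ with $Z_n(y)\ge M/N$. As $\sigma_M$ is leading, \eqref{clock} yields
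$$\E\Big[\sum_{n\ge\sigma_M}h_n\,\Big|\,\cF_{\sigma_M}\Big]\le b_N\,\E\Big[\sum_{n\ge\sigma_M,\ n\text{ leading}}h_n\,\Big|\,\cF_{\sigma_M}\Big]\le r_M/2 .$$
Now take $\ell=0$ and $\sigma=\sigma_M$ in \eqref{clock}. On $\cA$ the second sum there equals $W(Z_{\sigma_M}(y))$. Hence
$$W(Z_{\sigma_M}(y))\,\P(\cA\mid\cF_{\sigma_M})\le r_M/2\qquad\text{for all }y\in E.$$
By L\'evy's zero-one law, $\P(\cA\mid\cF_{\sigma_M})\to1$ a.s.\ on $\cA$.
\end{proof}

\subsection{The number of sites visited infinitely often}
Define
$$\mu(z,x):=\sum_{y\sim x}\ \prod_{u\ne x,y}\frac1{w(z_u)}=\frac{w(z_x)\sum_{y\sim x}w(z_y)}{\prod_uw(z_u)} .$$
The next bound is the one used in \cite{CL,CT}. We include the short proof.

\begin{lemma}\label{flux}
One has $\P_{z,x}(Z_n=z',X_n=x')\le\mu(z',x')/\mu(z,x)$ for all $n\ge n_0$ and all $(z',x')$.
\end{lemma}

\begin{proof}
This is clear for $n=n_0$. The predecessors of $(z',x')$ are the states $(z'-e_{x'},y)$ with $y\sim x'$. The product of $\mu(z'-e_{x'},y)$ and of the transition probability to $(z',x')$ equals $\prod_{u\ne x',y}1/w(z'_u)$. These products add up to $\mu(z',x')$, and we conclude by induction.
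\end{proof}

\begin{proposition}\label{volume}
Let $N\ge3$. If $\liminf_nnW(n)^{N-2}=0$, or if $E$ is bipartite, then $\P(\cA)=0$.
\end{proposition}

\begin{proof}
On $\cG_M$, the state $(z',x')$ at time $\sigma_M$ satisfies $z'_{x'}=M$, and $z'_u<M$ and $W(z'_u)\le r_M$ for $u\ne x'$. We sum the bound of Lemma \ref{flux} over these states. Fix $x'$ and the neighbour $y$ appearing in $\mu(z',x')$. There are at most $M$ values of $z'_y$. Each of the other $N-2$ coordinates contributes a factor
$$\sum_{\ell:\,W(\ell)\le r_M}1/w(\ell)\le r_M.$$
Thus $\P(\cG_M)\le N^2Mr_M^{N-2}/\mu(z,x)$. By Proposition \ref{nolag} and Fatou's lemma, $\P(\cA)\le\liminf_M\P(\cG_M)$. Taking $M=Nn$ proves the first case.

If $E$ is bipartite, the difference between the total counts of the two classes is determined by $x'$ and the initial state. So $z'_y$ is determined by the other coordinates, the factor $M$ disappears, and $\P(\cG_M)\to0$.
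\end{proof}

The bipartite case is already in \cite{CT}.

\begin{proof}[Proof of Theorem \ref{mono}]
For every $N\ge k+2$ we have $\liminf nW(n)^{N-2}=0$. So Proposition \ref{volume} and Section \ref{secframe} give $\P(S=E)=0$ whenever $\#E\ge k+2$. The last assertion follows from $n^{1/k}W(n)\le\sum_{\ell\ge n}\ell^{1/k}/w(\ell)$.
\end{proof}

\section{The pseudo-orbit theorem}\label{secpseudo}

We assume \eqref{hyp} in the rest of the paper. Extend $w$ to $[1,\infty)$ by making $\log w$ an affine function of $\log t$ between consecutive integers. On $(n,n+1)$ we then have $tw'(t)/w(t)=\alpha_n+o(1)$. After modifying finitely many values, $w$ is nondecreasing and
\begin{equation}\label{index}
1<\alpha_-\le tw'(t)/w(t)\le\alpha_+<\infty\qquad\text{for non-integer }t>1 .
\end{equation}
In particular $(t/s)^{\alpha_-}\le w(t)/w(s)\le(t/s)^{\alpha_+}$ for $1\le s\le t$.

The constants $c,C>0$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $E$ and $w$. We write $|\cdot|$ for the Euclidean norm and set $T_0=\{g\in\RR^E:\sum_xg_x=0\}$. Functions of one variable act on vectors coordinatewise.

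\begin{lemma}\label{linear}
There is $\kappa\in(0,1/(2N))$, depending only on $E$ and $w$, such that a.s.\ on $\cA$ one has $\min_yZ_n(y)\ge2\kappa n$ for all large $n$.
\end{lemma}

\begin{proof}
By \eqref{index}, $W(\ell)\asymp\ell/w(\ell)$, so $W(\ell)\ge c(\ell'/\ell)^{\alpha_--1}W(\ell')$ for $1\le\ell\le\ell'$. Proposition \ref{nolag} then gives $\min_yZ_{\sigma_M}(y)\ge cM$ for all large $M$. Apply this with $M=M_n\ge n/N$, noting that $\sigma_M\le n$.
\end{proof}

\subsection{The differential equation and its pseudo-orbits}
Let $\cP$ be the set of symmetric matrices $p$ which are positive on the edges of $E$, vanish elsewhere, and satisfy $\sum_{x,y}p_{xy}=1$. For $p\in\cP$ put $\pi^p_x=\sum_yp_{xy}$ and $K^p_{xy}=p_{xy}/\pi^p_x$. The kernel $K^p$ is irreducible, with invariant law $\pi^p$. For $z\in[1,\infty)^E$ define
$$H(z)=\la w(z),Aw(z)\ra,\qquad p_{xy}(z)=\frac{A_{xy}w(z_x)w(z_y)}{H(z)},\qquad\pi(z)=\pi^{p(z)} .$$
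At time $n$ the VRRW moves with the kernel $K^{p(Z_n)}$. By \eqref{index}, for large $t$ and $z,z'\in[\kappa t,t]^E$,
\begin{equation}\label{lip}
H(z)\asymp w(t)^2,\qquad\min_{x\sim y}p_{xy}(z)\ge c,\qquad|p(z)-p(z')|\le C|z-z'|/t .
\end{equation}

\begin{lemma}\label{average}
Let $\delta>0$ and $n\ge1$. Let $(Y_j,p^j)_{j\ge n}$ be an adapted process in $E\times\cP$, and $\tau\ge n$ a stopping time. Assume that on $\{j<\tau\}$ the conditional law of $Y_{j+1}$ is $K^{p^j}(Y_j,\cdot)$ and $\min_{x\sim y}p^j_{xy}\ge\delta$. Assume also that $|p^{j+1}-p^j|\le1/(\delta j)$ on $\{j+1<\tau\}$. Then
$$\xi_j:=\sum_{n\le i<j\wedge\tau}\big(e_{Y_{i+1}}-\pi^{p^i}\big)$$
satisfies $\E[\max_{n\le j\le l}|\xi_j|^2]\le C_\delta\,l$ for all $l\ge n$, where $C_\delta$ depends only on $E$ and $\delta$.
\end{lemma}

\begin{proof}
The fundamental matrix $\Phi^p=(\mathrm{Id}-K^p+\one\pi^p)^{-1}$ is smooth in $p$. It is therefore bounded and Lipschitz on $\{p\in\cP:\min_{x\sim y}p_{xy}\ge\delta\}$. Its rows satisfy $\Phi^p(x)-K^p\Phi^p(x)=e_x-\pi^p$. With $p=p^i$, the $i$-th term of $\xi_j$ equals
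$$\big[\Phi^p(Y_{i+1})-K^p\Phi^p(Y_i)\big]+\big[K^p\Phi^p(Y_i)-K^p\Phi^p(Y_{i+1})\big].$$
The first brackets are bounded martingale increments. By summation by parts, the sum of the second brackets is at most $C_\delta(1+\log l)$ in norm. Doob's inequality concludes the proof.
\end{proof}

For $t\ge n$ set $\eps_n(t)=t^{-1/2}\log(et/n)$. Then $\eps_n(t)\le2/\sqrt n$. Moreover, by \eqref{index},
\begin{equation}\label{tail}
\int_t^\infty\frac{\eps_n(t')}{w(t')^{\beta}}\,dt'\le C\,\frac{t\,\eps_n(t)}{w(t)^{\beta}}\qquad\text{for }1/2\le\beta\le1 .
\end{equation}
A \emph{$B$-pseudo-orbit} on an interval with left endpoint $n$ is a Lipschitz path $\zeta$ in $\RR^E$ such that
$$\sum_x\zeta_x(t)=t,\qquad\min_x\zeta_x(t)\ge\kappa t,\qquad|\dot\zeta(t)-\pi(\zeta(t))|\le B\eps_n(t)\ \text{ a.e.}$$

\begin{lemma}\label{shadow}
There is $B$, depending only on $E$ and $w$, such that the following holds for all large $n$. Start the walk at time $n$ from any state with $\min Z_n\ge2\kappa n$, and let $\tau=\inf\{j\ge n:\min Z_j<2\kappa j\}$. With probability at least $3/4$, there is a $B$-pseudo-orbit $\zeta$ on $[n,\tau]$ (on $[n,\infty)$ if $\tau=\infty$) such that $\zeta(n)=Z_n$ and
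\begin{equation}\label{close}
|\zeta(j)-Z_j|\le Bj\eps_n(j)\qquad\text{for all integers }n\le j\le\tau .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{lip}, Lemma \ref{average} applies to $(X_j,p(Z_j))$. For $i\ge0$ and $C_1>0$, Chebyshev's inequality gives
$$\P\big(|\xi_j|>C_1j\eps_n(j)\text{ for some }j\in[2^in,2^{i+1}n]\big)\le\frac{C}{C_1^2(1+i)^2}.$$
For a suitable $C_1$, we thus have $|\xi_j|\le C_1j\eps_n(j)$ for all $j\ge n$ with probability at least $3/4$. On this event, let $\zeta$ be the linear interpolation of $Z_j-\xi_j$. For $j<\tau$ and $t\in(j,j+1)$, we have $\dot\zeta(t)=\pi(Z_j)$ and $|\zeta(t)-Z_j|\le Ct\eps_n(t)$. Hence $\min\zeta(t)\ge\kappa t$ if $n$ is large, and \eqref{lip} bounds $|\pi(Z_j)-\pi(\zeta(t))|$ by $C\eps_n(t)$.
\end{proof}

\subsection{The starting points of pseudo-orbits}
The next theorem says that if $\P(\cA)>0$, then the starting points of infinite pseudo-orbits fill arbitrarily large balls on the scale $\sqrt n$, up to a fixed precision.

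\begin{theorem}\label{dense}
Assume that $E$ is not bipartite. There is $B$, depending only on $E$ and $w$, with the following property. Let $\cE\subset\cA$ have positive probability, and let $L\ge1$. Then there are arbitrarily large $n$, and points $z\in[\kappa n,n]^E$, such that for every $g\in T_0$ with $|g|\le L$ there is a $B$-pseudo-orbit $\zeta^g$ on $[n,\infty)$ satisfying
\begin{equation}\label{start}
|\zeta^g(n)-z-g\sqrt n|\le B\sqrt n .
\end{equation}
Moreover, some trajectory in $\cE$ satisfies $|\zeta^g(j)-Z_j|\le Bj\eps_n(j)$ for all $j\ge n$.
\end{theorem}

\begin{proof}
By Lemma \ref{linear}, there is $l_0$ such that
$$\cE':=\cE\cap\{\min Z_j\ge2\kappa j\text{ for all }j\ge l_0\}$$
has positive probability. Let $\eta\in(0,1)$, to be chosen as a function of $L$. By L\'evy's zero-one law, for arbitrarily large $l\ge l_0$ there is a history up to time $l$ under whose conditional law $\P'$ we have $\P'(\cE')>1-\eta$. Fix such a history and put $n=2l$. Define
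$$z^l=Z_l,\qquad z^{j+1}=z^j+\pi(z^j),\qquad z=z^n.$$
For $l\le j\le n$, the point $z^j$ and all possible values of $Z_j$ lie in $[\kappa n,n]^E$.

Consider the linear map which sends a symmetric matrix $\beta$, supported on the edges, to the vector $(\sum_y\beta_{xy})_x$. A vector $f$ orthogonal to its image satisfies $f_x+f_y=0$ on every edge. As $E$ is connected and has an odd cycle, $f=0$. So the map is onto. Given $g\in T_0$ with $|g|\le L$, choose a preimage $\beta$ of $g$ with $|\beta|\le CL$, and set
$$p^j=p(z^j)+2\beta/\sqrt n .$$
If $l$ is large in terms of $L$, then $p^j\in\cP$, and these matrices satisfy the hypotheses of Lemma \ref{average} with a $\delta$ that does not depend on $L$.

Let $\tilde\P$ be the law of the inhomogeneous Markov chain which starts from $X_l$ and uses the kernels $K^{p^j}$, $l\le j<n$. Its counts satisfy
$$Z_j=z^j+2(j-l)g/\sqrt n+\xi_j,\qquad\tilde\E|\xi_j|^2\le Cn .$$
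Therefore $\cG:=\{|Z_n-z-g\sqrt n|\le B\sqrt n\}$ has $\tilde\P(\cG)\ge1/2$, for some $B$ depending only on $E$ and $w$.

Under both $\tilde\P$ and $\P'$, the transition probabilities along edges are bounded below during $[l,n]$. By the chain rule and \eqref{lip}, the relative entropy $\mathrm{Ent}$ of $\tilde\P$ with respect to $\P'$ on this interval satisfies
$$\mathrm{Ent}\le C\sum_{j=l}^{n-1}\tilde\E|p^j-p(Z_j)|^2\le C\sum_{j=l}^{n-1}\Big(\frac{L^2}n+\frac{\tilde\E|Z_j-z^j|^2}{n^2}\Big)\le CL^2 .$$
The entropy inequality $\tilde\P(\cG)\log(1/\P'(\cG))\le\mathrm{Ent}+\log2$ now bounds $\P'(\cG)$ from below by a positive number which depends on $L$, but not on $\eta$, $l$ or $g$. We take $\eta$ to be half of this number.

Since $\P'(\cG)\ge2\eta$ and $\P'(\cE')>1-\eta$, there is a history up to time $n$, belonging to $\cG$, given which $\cE'$ has probability greater than $1/2$. Given this history, $\cE'$ and the event of Lemma \ref{shadow} occur together with positive probability. On $\cE'$ we have $\tau=\infty$, so this provides $\zeta^g$, after increasing $B$ if needed.
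\end{proof}

From now on $B$ is fixed so that Lemma \ref{shadow} and, when $E$ is not bipartite, Theorem \ref{dense} hold. We drop it from the terminology. The constants $c,C$ never depend on $L$.

\section{Almost sure localization on a clique}\label{secclique}

Set $Q(f)=\la f,Af\ra$ and $\rho(t)=\int_t^\infty dt'/w(t')$. To a pseudo-orbit $\zeta$ on $[n,\infty)$ we associate the scalar and the vector
$$s(t)=\int_t^\infty\frac{dt'}{H(\zeta(t'))},\qquad\theta(t)=\int_t^\infty\frac{w(\zeta(t'))}{H(\zeta(t'))}\,dt' .$$
By \eqref{index} and \eqref{lip}, $s(t)\asymp t/w(t)^2$. Since $\pi_x(z)=w(z_x)(Aw(z))_x/H(z)$, we have
$$\frac d{dt}\rho(\zeta)=-\frac{Aw(\zeta)}{H(\zeta)}+O\Big(\frac{\eps_n(t)}{w(t)}\Big).$$
Integrating and using \eqref{tail}, we obtain
\begin{equation}\label{rho}
\rho(\zeta(t))=A\theta(t)+R(t),\qquad|R(t)|\le Ct\eps_n(t)/w(t).
\end{equation}
Write $\nu=\sqrt n/w(n)$, so that $|R(n)|\le C\nu$.

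\begin{lemma}\label{cone}
Let $\zeta$ and $\tilde\zeta$ be pseudo-orbits on $[n,\infty)$, and let $t,\tilde t\ge n$ satisfy $s(t)=\tilde s(\tilde t)$. Then $t\asymp\tilde t$, and
$$Q\big(\theta(t)-\tilde\theta(\tilde t)\big)\le C\nu^2 .$$
\end{lemma}

\begin{proof}
We have $t/w(t)^2\asymp\tilde t/w(\tilde t)^2$, so $t\asymp\tilde t$ by \eqref{index}. Parametrize both paths by the common value $s$, and let $\Delta=\theta-\tilde\theta$. Then $\Delta\to0$ as $s\to0$, and $d\Delta/ds=w(\zeta)-w(\tilde\zeta)$.

Put $d_x=\rho(\zeta_x)-\rho(\tilde\zeta_x)$. As $w$ increases and $\rho$ decreases, \eqref{index} gives
$$w(\zeta_x)-w(\tilde\zeta_x)=-m_xd_x\qquad\text{with }0\le m_x\le Cw(t)^2/t .$$
Hence, by \eqref{rho},
$$\frac{d}{ds}Q(\Delta)=-2\sum_xm_xd_x\big(d_x-R_x+\tilde R_x\big)\le\frac12\sum_xm_x(R_x-\tilde R_x)^2\le C\log^2(et/n).$$
Finally $|ds|=dt/H(\zeta(t))\le Cdt/w(t)^2$, and
$$\int_n^\infty\frac{\log^2(et/n)}{w(t)^2}\,dt\le C\nu^2 .\qedhere$$
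\end{proof}

\begin{proposition}\label{clique}
If $E$ is not a complete graph, then $\P(\cA)=0$.
\end{proposition}

\begin{proof}
By Proposition \ref{volume}, we may assume that $E$ is not bipartite. Suppose that $\P(\cA)>0$, and apply Theorem \ref{dense} with $\cE=\cA$, a large $L$, and $n\ge L^4$. By \eqref{start} and Taylor's formula,
$$\rho(\zeta^g_x(n))=\rho(z_x)-\sqrt n\,g_x/w(z_x)+O(\nu),$$
because the second order term is $O(L^2/w(n))=O(\nu)$. With \eqref{rho}, this gives
\begin{equation}\label{diff}
\big(A\theta^0(n)-A\theta^g(n)\big)_x=\sqrt n\,g_x/w(z_x)+O(\nu)\qquad\text{for all }x\in E.
\end{equation}

\emph{Case 1: $A$ is singular.} Fix a nonzero $f\in\ker A$. Since $A$ is nonnegative and has no zero column, there are sites with $f_x>0>f_y$. Take $g=L(e_x-e_y)/2$. The scalar product of \eqref{diff} with $f$ gives $0\ge cL\nu-C\nu$, which is false for large $L$.

\emph{Case 2: $A$ is invertible.} Two non-adjacent sites span a plane on which $Q$ vanishes. By the min-max principle, the second largest eigenvalue $\lambda_2$ of $A$ is nonnegative, hence positive. In the plane spanned by eigenvectors for the two largest eigenvalues, choose a unit vector $f$ with $\la f,Aw(z)\ra=0$. Then $Q(f)\ge\lambda_2$. The vector
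$$g_x=\frac LN\,\frac{w(z_x)}{w(n)}\,(Af)_x$$
belongs to $T_0$ and has norm at most $L$. For this $g$, \eqref{diff} reads
$$\theta^0(n)-\theta^g(n)=(L/N)\nu f+O(\nu).$$

Name the paths $\zeta^0,\zeta^g$ as $\zeta,\tilde\zeta$, in such an order that $s(n)\le\tilde s(n)$. Let $\tilde t\ge n$ satisfy $\tilde s(\tilde t)=s(n)$. Then
$$\Delta:=\theta(n)-\tilde\theta(\tilde t)=\pm(L/N)\nu f+\phi+O(\nu),\qquad\phi:=\int_n^{\tilde t}\frac{w(\tilde\zeta(t))}{H(\tilde\zeta(t))}\,dt .$$
By Lemma \ref{cone}, $\tilde t\asymp n$ and $Q(\Delta)\le C\nu^2$. All coordinates of $\phi$ are thus comparable to $(\tilde t-n)/w(n)$, so $Q(\phi)\ge c|\phi|^2$. Expanding $Q(\Delta)$ gives
$$c|\phi|^2-CL\nu|\phi|-CL^2\nu^2\le C\nu^2 .$$
Hence $|\phi|\le CL\nu$ and $\tilde t-n\le CL\sqrt n$.

It follows that $w(\tilde\zeta_x(t))=w(z_x)(1+O(L/\sqrt n))$ on $[n,\tilde t]$. As $n\ge L^4$, we get $\phi=\lambda w(z)+O(\nu)$ for some $\lambda\ge0$ with $|\lambda w(z)|\le CL\nu$. The vectors $f$ and $w(z)$ are orthogonal for $Q$, and $Q(w(z))>0$. Therefore
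$$Q(\Delta)\ge(L/N)^2\nu^2Q(f)+\lambda^2Q(w(z))-CL\nu^2\ge\big(\lambda_2L^2/N^2-CL\big)\nu^2 .$$
For large $L$ this contradicts $Q(\Delta)\le C\nu^2$.
\end{proof}

\section{The case of a complete graph}\label{seccomplete}

In this section $E$ is complete and $N\ge3$, so that $E$ is not bipartite. Set $\gamma=(N-2)/(N-1)\in[1/2,1)$. By \eqref{index}, the series $\sum w(n)^\gamma/n^2$ converges if and only if
\begin{equation}\label{integral}
\int_1^\infty\frac{w(t)^\gamma}{t^2}\,dt<\infty .
\end{equation}

\subsection{The integral test}
Along a pseudo-orbit $\zeta$ starting at time $n$, define
$$\psi_x(t)=\int_1^{\zeta_x(t)}\frac{dt'}{w(t')^\gamma},\qquad a_x(t)=w(\zeta_x(t))^{1/(N-1)} .$$
Then
$$\dot\psi_x=\frac{a_x\sum_ua_u^{N-1}-a_x^N}{H(\zeta)}+O\Big(\frac{\eps_n(t)}{w(t)^\gamma}\Big).$$
Taking differences, we find
\begin{equation}\label{gap}
\dot\psi_y-\dot\psi_x=\frac{(a_y-a_x)\Lambda_{xy}}{H(\zeta)}+O\Big(\frac{\eps_n(t)}{w(t)^\gamma}\Big),
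\end{equation}
where
$$\Lambda_{xy}=\sum_ua_u^{N-1}-\sum_{i=0}^{N-1}a_x^ia_y^{N-1-i}.$$
The coordinates $\psi_x$ are chosen so that $\Lambda_{xy}$ vanishes when all the $a_u$ are equal. The drift of the gaps is then quadratic. By \eqref{index} and \eqref{lip}, when $\zeta_y\ge\zeta_x$,
\begin{equation}\label{orders}
a_y-a_x\asymp\frac{w(t)}t(\psi_y-\psi_x),\qquad a_u^{N-2}\asymp w(t)^\gamma,\qquad H(\zeta)\asymp w(t)^2 .
\end{equation}

\begin{proposition}\label{stable}
Assume \eqref{integral}. If the walk starts with all counts equal to a large enough integer, then with probability at least $3/4$ one has $\min Z_j\ge2\kappa j$ at all times.
\end{proposition}

\begin{proof}
Let $n$ be the starting time, and work on the event of Lemma \ref{shadow}. Put $D=\max_x\psi_x-\min_x\psi_x$, so that $D(n)=0$. Each of the two sums in $\Lambda_{xy}$ has $N$ terms, all lying between $\min_ua_u^{N-1}$ and $\max_ua_u^{N-1}$. Hence
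$$|\Lambda_{xy}|\le Cw(t)^\gamma\big(\max_ua_u-\min_ua_u\big).$$
By \eqref{gap} and \eqref{orders}, almost everywhere,
$$\dot D\le C\,\frac{w(t)^\gamma}{t^2}\,D^2+C\,\frac{\eps_n(t)}{w(t)^\gamma}.$$
Up to the first time at which $D=1$, this and \eqref{tail} give
$$D(t)\le C\int_n^\infty\frac{w(t')^\gamma}{t'^2}\,dt'+C\,\frac{\sqrt n}{w(n)^\gamma}.$$
The right side tends to $0$ as $n\to\infty$, by \eqref{integral} and because $\gamma\alpha_->1/2$. So if $n$ is large, $D\le1$ up to time $\tau$. It follows that
$$|\zeta_x(t)-\zeta_y(t)|\le w(t)^\gamma\le t\int_n^\infty\frac{w(t')^\gamma}{t'^2}\,dt' .$$
Together with \eqref{close}, this shows that $Z_j/j$ is as close as we wish to $\one/N$, uniformly in $n\le j\le\tau$, when $n$ is large. Since $2\kappa<1/N$, we must have $\tau=\infty$.
\end{proof}

\begin{proposition}\label{unstable}
If \eqref{integral} fails, then $\P(\cA)=0$.
\end{proposition}

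\begin{proof}
We first show that for every pseudo-orbit $\zeta$ on $[n,\infty)$, the two smallest coordinates of $\zeta(n)$ differ by at most $C\sqrt n$. Let $x$ minimize $\zeta_x(n)$, and put
$$D(t)=\min_{y\ne x}\psi_y(t)-\psi_x(t).$$
For almost every $t$, we have $\dot D=\dot\psi_y-\dot\psi_x$, with $y$ achieving the minimum. If $D(t)\ge0$, then $a_x\le a_y\le a_u$ for all $u\ne x$. Therefore
$$\Lambda_{xy}\ge\sum_{i=1}^{N-2}\big(a_y^{N-1}-a_x^ia_y^{N-1-i}\big)\ge a_y^{N-2}(a_y-a_x).$$
By \eqref{gap} and \eqref{orders}, there is $C_1$ such that, while $D\ge0$,
$$\dot D\ge c\,\frac{w(t)^\gamma}{t^2}\,D^2-C_1\frac{\eps_n(t)}{w(t)^\gamma}.$$
Let $\bar D(t)=D(t)-C_1\int_t^\infty\eps_n(t')w(t')^{-\gamma}dt'$. While $\bar D>0$, its derivative is at least $c\,w(t)^\gamma t^{-2}\bar D^2$. If $\bar D(n)>0$, then $\bar D$ stays positive, and integration gives
$$\frac1{\bar D(n)}\ge c\int_n^\infty\frac{w(t)^\gamma}{t^2}\,dt=\infty,$$
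which is impossible. So $\bar D(n)\le0$, and $D(n)\le C\sqrt n/w(n)^\gamma$ by \eqref{tail}. The two smallest coordinates of $\zeta(n)$ differ by at most $w(n)^\gamma D(n)\le C\sqrt n$, as claimed.

Now suppose that $\P(\cA)>0$, and apply Theorem \ref{dense} with $\cE=\cA$. Let $x$ minimize $z_x$, and take $g=L(\one/N-e_x)$. By \eqref{start},
$$\zeta^g_y(n)-\zeta^g_x(n)\ge(L-2B)\sqrt n\qquad\text{for all }y\ne x.$$
This contradicts the claim when $L$ is large.
\end{proof}

\subsection{Convergence towards the uniform measure}
Assume now that $\alpha_n\to\alpha$. For a probability vector $v$ with positive coordinates, set
$$H_\alpha(v)=\la v^\alpha,Av^\alpha\ra,\qquad\pi^\alpha_x(v)=\frac{v_x^\alpha(Av^\alpha)_x}{H_\alpha(v)},\qquad F(v)=\pi^\alpha(v)-v .$$
We use three deterministic facts from \cite[Lemma 3.2 and Section 4]{BRS}, valid for all $\alpha>1$ and $N\ge3$.
\begin{itemize}
\item[(a)] $\la\nabla H_\alpha(v),F(v)\ra>0$ unless $F(v)=0$. Indeed, this quantity is $2\alpha/H_\alpha(v)$ times the variance of $x\mapsto v_x^{\alpha-1}(Av^\alpha)_x$ under $v$.
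\item[(b)] $F$ has finitely many zeros with positive coordinates.
\item[(c)] At each such zero other than $\one/N$, the differential of $F$ on $T_0$ has a positive eigenvalue.
\end{itemize}

\begin{lemma}\label{converge}
Almost surely on $\cA$, the sequence $Z_n/n$ converges to a zero of $F$ with positive coordinates.
\end{lemma}

\begin{proof}
By Theorem \ref{dense}, applied to the part of $\cA$ where the conclusion fails, it suffices to prove this convergence for $\zeta(t)/t$, where $\zeta$ is any pseudo-orbit on $[n,\infty)$. The path $v(s)=e^{-s}\zeta(e^s)$ stays in the compact set $\{\min v\ge\kappa\}$. On this set $w(tv_x)/w(t)\to v_x^\alpha$ uniformly, so $\dot v=F(v)+o(1)$.

By (a), at large times $H_\alpha(v(s))$ cannot cross downwards a given level which is not the value of $H_\alpha$ at a zero of $F$. By (b) such levels are dense, so $H_\alpha(v(s))$ converges. Suppose that a limit point of $v$ is not a zero of $F$. Since $v$ has bounded speed, $H_\alpha(v(s))$ would then increase by a fixed amount on arbitrarily late time intervals, which is impossible. The limit set of $v$ is therefore a connected set of zeros of $F$, hence a single point.
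\end{proof}

\begin{proposition}\label{uniform}
Almost surely on $\cA$, the sequence $Z_n/n$ converges to $\one/N$.
\end{proposition}

\begin{proof}
Otherwise, by Lemma \ref{converge} and (b), there is a zero $v^*\ne\one/N$ of $F$ such that $\cA\cap\{Z_n/n\to v^*\}$ has positive probability. In this proof constants may depend on $v^*$.

Let $\Pi$ be the gradient of $h\mapsto\frac12\log\sum_{x,y}A_{xy}e^{h_x+h_y}$. It is unchanged when a constant is added to all coordinates of $h$. We have $\pi(z)=\Pi(\log w(z))$ and $\pi^\alpha(v)=\Pi(\alpha\log v)$. Thus
$$J:=D\pi^\alpha(v^*)=\alpha\,D\Pi(\alpha\log v^*)\,\mathrm{diag}(1/v^*).$$
The operator $J$ preserves $T_0$ and is self-adjoint for $\la f,f'\ra_*=\sum_xf_xf'_x/v^*_x$. By (c), it has a unit eigenvector $f\in T_0$ with eigenvalue $\lambda>1$. Fix $\lambda_0\in(1,\lambda)$ outside the spectrum of $J$, and set $q(d)=\la d,(J-\lambda_0)d\ra_*$.

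Let $\delta>0$. Since $tw'(t)/w(t)\to\alpha$, the mean value theorem gives $r>0$ such that, for large $t$,
\begin{equation}\label{linearize}
\big|t(\pi(z)-\pi(z'))-J(z-z')\big|\le\delta|z-z'|
\end{equation}
whenever $z/t$ and $z'/t$ are within $2r$ of $v^*$. For some $j_0$, the event
$$\cE=\cA\cap\{|Z_j/j-v^*|\le r\text{ for all }j\ge j_0\}$$
has positive probability. Apply Theorem \ref{dense} to $\cE$, with $g=Lf$ and $n$ large. Then $\zeta^0(t)/t$ and $\zeta^g(t)/t$ stay within $2r$ of $v^*$ for all $t\ge n$. By \eqref{linearize}, the difference $d=\zeta^g-\zeta^0\in T_0$ satisfies
$$|t\dot d-Jd|\le\delta|d|+2Bt\eps_n(t).$$
We have $|(J-\lambda_0)d|_*\ge c|d|$. So if $\delta$ was chosen small enough,
\begin{align*}
t\,\frac d{dt}q(d)&\ge2\lambda_0q(d)+2|(J-\lambda_0)d|_*^2-C\delta|d|^2-C|d|\,t\eps_n(t)\\
&\ge2\lambda_0q(d)-Ct\log^2(et/n).
\end{align*}
Since $|d(t)|=O(t)$ and $\lambda_0>1$, we have $t^{-2\lambda_0}q(d(t))\to0$. Integrating the derivative of this function over $[n,\infty)$ gives $q(d(n))\le Cn$. On the other hand $d(n)=L\sqrt nf+O(\sqrt n)$ by \eqref{start}, so $q(d(n))\ge(cL^2-CL)n$. These two bounds are incompatible for large $L$.
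\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We return to the walk on $G$. By Section \ref{secframe}, part (i) follows from Proposition \ref{clique}, Lemma \ref{linear} and Proposition \ref{uniform}, the case $\#S=2$ being immediate. If the series in \eqref{test} diverges, then $k\ge3$, and $\P(S=I)=0$ by Proposition \ref{unstable}.

Suppose that the series converges, and let $\ell$ be large. With positive probability the walk follows a shortest path to $I$, and then runs cyclically through $I$ until each of its sites has been visited exactly $\ell$ times. Apply Lemma \ref{restrict} to this history, with $E=I$. For the walk on $I$, the event that $\min Z_j\ge2\kappa j$ at all times has positive probability. This is Proposition \ref{stable} if $k\ge3$, and it is obvious if $k=2$. The finitely many outer neighbours of $I$ have frozen weights. So on this event there is a constant $C'$ such that the $j$-th factor of \eqref{density} is at least $(1+C'/w(2\kappa j))^{-1}$. By \eqref{strong} the product is positive, and thus $\P(S=I)>0$.
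\end{proof}

\end{document}
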